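\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ar}{\partial}
\newcommand{\ext}{{\textstyle\bigwedge}}
\allowdisplaybreaks

\begin{document}

\title[Quermassintegrals without convexity]{Brunn--Minkowski inequality for
quermassintegrals of nonconvex sets and symmetrization for Hessian equations}
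\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Brunn--Minkowski inequality and the sharp Alexandrov--Fenchel
inequalities for the quermassintegrals of all regular sublevel sets of smooth,
proper, strictly $(k+1)$-convex functions on $\mathbb R^n$. Such sets need not
be convex, star-shaped or connected, and may have nontrivial topology.
Approximation from outside extends both inequalities to all nonempty compact
sets. As a consequence we obtain the P\'olya--Szeg\H o principle, the Talenti
comparison and the Faber--Krahn inequality for the $k$-Hessian operator in
convex domains, and in a larger class of domains, with no hypothesis on the
level sets of the functions involved. Trudinger's symmetrization theory of 1997
rests on quermassintegral inequalities whose proof is incomplete, and for
$3\leq k\leq n-1$ these three results have since required an extra hypothesis
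such as convexity of the level sets.
\end{abstract}
\maketitle

\section{Introduction}

The quermassintegrals of convex bodies satisfy two classical families of
inequalities. Let $\Om\subset\R^n$, $n\geq3$, be a bounded open set with smooth
boundary, and let $\si_j(\ka)$ be the $j$-th elementary symmetric function of
its principal curvatures. Put
\begin{equation}\label{eq:W}
W_0(\Om)=|\Om|,\qquad
W_k(\Om)=\int_{\ar\Om}\si_{k-1}(\ka)\,dA\quad(1\leq k\leq n-1),
\end{equation}
and let $r_k(\Om)$ be the radius of the ball with the same value of $W_k$. For
convex sets, the general Brunn--Minkowski theorem and the Alexandrov--Fenchel
inequalities state that
\begin{align}
\label{eq:BM}
r_k(\Om_1+\Om_2)&\geq r_k(\Om_1)+r_k(\Om_2),\\
\label{eq:AF}
r_{k+1}(\Om)&\geq r_k(\Om).
\end{align}
See Schneider \cite[Chapter~7]{S}. When $k=0$, neither needs convexity. For
$k\geq1$, \eqref{eq:AF} is conjectured to hold whenever $\Om$ is
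\emph{$k$-convex}, that is, $\si_1(\ka),\dots,\si_k(\ka)>0$ on $\ar\Om$.
Trudinger \cite{T1} proposed a proof, but it is incomplete, as Guan and Li
\cite{GL} point out. They proved \eqref{eq:AF} for star-shaped $k$-convex
domains. J.~Li \cite{Li} extended this to spiral-star-shaped domains, and Sheng
and Wang \cite{SW} treated axisymmetric hypersurfaces. For $(k+1)$-convex
domains, Chang and Wang \cite{CW} obtained non-sharp constants and Qiu \cite{Q}
obtained the sharp comparison with volume. The case $k=1$ holds for outward
minimizing sets by an argument of Huisken, see \cite{FS,AFM}, and for all mean
convex surfaces in $\R^3$ by \cite{LL2,X1,X2}. Li and Li \cite{LL1} proved the
case $k=n-2$ for hypersurfaces diffeomorphic to a sphere.

Less is known about \eqref{eq:BM}. Akman \cite{Ak} recently removed convexity
from the Brunn--Minkowski inequality for $p$-capacity of Borell \cite{Bo} and
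Colesanti and Salani \cite{CS}. Letting $p\to1$ in his theorem, as Zhao \cite{Z}
does, gives an inequality for the perimeter of outward minimizing hulls, which
corresponds to $k=1$. For $2\leq k\leq n-2$ we know of no version of
\eqref{eq:BM} for nonconvex sets, even star-shaped ones.

In this paper we carry Akman's method over to quermassintegrals. We call $\Om$
\emph{globally $k$-convex}, and write $\Om\in\G_k$, if $\Om=\{\phi<0\}$, where
$\phi\in C^\infty(\R^n)$ tends to $+\infty$ at infinity, has $0$ as a regular
value, and satisfies $\si_1(D^2\phi),\dots,\si_{k+1}(D^2\phi)>0$ everywhere.
Such sets are $k$-convex. For a nonempty compact set $E$ put
\begin{equation}\label{eq:Phi}
\Phi_k(E)=\inf\{r_k(\Om):\ E\subset\Om,\ \Om\in\G_k\}.
\end{equation}
This extends $r_k$ from convex bodies and from closures of sets in $\G_k$
(Lemma~\ref{lem:Phi}).

\begin{mytheorem}\label{thmA}
Let $1\leq k\leq n-1$.
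\begin{itemize}
\item[(a)] If $\Om_1,\Om_2,\Om\in\G_k$ and $\Om_1+\Om_2\subset\Om$, then
\begin{equation}\label{eq:A}
r_k(\Om)\geq r_k(\Om_1)+r_k(\Om_2).
\end{equation}
\item[(b)] If $E_1,E_2\subset\R^n$ are nonempty compact sets and $0<\la<1$, then
\[
\Phi_k(\la E_1+(1-\la)E_2)\geq\la\Phi_k(E_1)+(1-\la)\Phi_k(E_2).
\]
\item[(c)] In part $(a)$, let $k\leq n-2$ and let $\Om_1,\Om_2$ be connected.
Then equality holds in \eqref{eq:A} if and only if $\Om_1$ and $\Om_2$ are
convex and homothetic and $\Om=\Om_1+\Om_2$.
\end{itemize}
\end{mytheorem}

Adding a small ball and differentiating gives the second family.

\begin{mytheorem}\label{thmB}
\begin{itemize}
\item[(a)] If $1\leq k\leq n-2$ and $\Om\in\G_k$, then
\[
r_0(\Om)\leq r_1(\Om)\leq\dots\leq r_k(\Om)\leq r_{k+1}(\Om).
\]
All these inequalities are strict unless $\Om$ is a ball.
\item[(b)] Every nonempty compact set $E\subset\R^n$ satisfies
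$\Phi_1(E)\leq\Phi_2(E)\leq\dots\leq\Phi_{n-1}(E)$.
\end{itemize}
\end{mytheorem}

The class $\G_k$ contains every $k$-convex domain whose exterior is smoothly
foliated by $k$-convex hypersurfaces (Lemma~\ref{lem:defining} $(c)$). This
includes the star-shaped ones, and any domain from which an inverse curvature
flow sweeps out the exterior smoothly, which is the mechanism in \cite{GL,Li}.
The class is much larger than that. Let $g$ be a smooth function on
$\R^{n-k-1}$ with bounded Hessian, with $g\to+\infty$ at infinity, and with $0$
as a regular value. For large $\Lambda$, the set
\[
\{(x',x'')\in\R^{n-k-1}\times\R^{k+1}:\ g(x')+\Lambda|x''|^2<0\}
\]
belongs to $\G_k$, and it has the homotopy type of $\{g<0\}$. Most importantly
for us, $\G_k$ is closed under passing to sublevel sets of solutions of Hessian
equations (Lemma~\ref{lem:defining} $(e)$).

This is the situation in which \eqref{eq:AF} is needed for symmetrization. Tso
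\cite{Ts} used \eqref{eq:AF} to compare a solution of a $k$-Hessian equation
with a radial one, assuming that its level sets are convex. Trudinger \cite{T2}
developed the theory without that assumption, relying on \cite{T1}. Because of
the gap in \cite{T1}, later work such as \cite{DGX} and the Faber--Krahn
inequality of Gavitone \cite{Ga} again assumes convex level sets. Convexity of
the domain is known to imply this only in special cases, such as $k=2$ and $n=3$
for the eigenfunction \cite{LMX}. We remove the assumption.

Call $u\in C^\infty(\Om)\cap C^{0,1}(\bar\Om)$ \emph{$k$-admissible} if $u=0$ on
$\ar\Om$ and $\si_j(D^2u)>0$ in $\Om$ for $1\leq j\leq k$. Wang \cite{W} proved
that on a connected $(k-1)$-convex domain there is exactly one
$\la_k(\Om)>0$ for which
\[
\si_k(D^2u)=\la_k(\Om)\,|u|^k
\]
has a $k$-admissible solution, and that this solution is unique up to a positive
factor. Write $b_k=\binom{n-1}{k-1}|\mathbb S^{n-1}|$.

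\begin{mytheorem}\label{thmC}
Let $2\leq k\leq n-1$ and $\Om\in\G_{k-1}$. In particular, $\Om$ may be any
smooth $(k-1)$-convex domain which is convex or star-shaped. Put
$R=r_{k-1}(\Om)$, and let $u$ be $k$-admissible in $\Om$.
\begin{itemize}
\item[(a)] There is a nondecreasing Lipschitz function $v$ on $[0,R]$ with
$v(R)=0$ such that $u^\star(x)=v(|x|)$ satisfies
$\{u^\star<t\}=B(0,r_{k-1}(\{u<t\}))$ for all regular values $t\in(\min u,0)$.
Moreover, $\|u\|_{L^q(\Om)}\leq\|u^\star\|_{L^q(B(0,R))}$ for $q\geq1$, and
\begin{equation}\label{eq:PS}
\int_\Om|u|\,\si_k(D^2u)\,dx\geq\frac{b_k}{k}\int_0^Rr^{n-k}v'(r)^{k+1}\,dr.
\end{equation}
\item[(b)] Let $f=\si_k(D^2u)$, extended by zero, and let $f^\#$ be its
symmetric decreasing rearrangement. Then
\begin{equation}\label{eq:Talenti}
|u^\star(x)|\leq\int_{|x|}^R
\left(\frac{k}{b_k}\,r^{k-n}\int_{B(0,r)}f^\#\,dy\right)^{1/k}dr .
\end{equation}
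\item[(c)] If $\Om$ is connected, then $\la_k(\Om)\geq\la_k(B(0,R))$, with
equality if and only if $\Om$ is a ball.
\end{itemize}
\end{mytheorem}

The right-hand side of \eqref{eq:PS} is the Hessian integral of $u^\star$, and
that of \eqref{eq:Talenti} is the modulus of the radial solution of the
Dirichlet problem in $B(0,R)$ with datum $f^\#$. The case $k=1$ of
Theorem~\ref{thmB}, and with it the case $k=2$ of Theorem~\ref{thmC}, can also
be deduced from Huisken's inequality.

\begin{remark}
We do not prove \eqref{eq:AF} for every $k$-convex domain. For instance, a thin
solid torus of revolution in $\R^3$ is $1$-convex but is not in $\G_1$, since a
function $\phi$ as above is subharmonic on the flat disk which spans the hole.
\end{remark}

From \cite{Ak} we take the following idea. One convolves the two exterior
functions level by level, compares the result with the exterior function of the
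sum, and reads off the inequality at infinity. Convexity of the level sets is
not needed, because the comparison uses only first and second order information
at an optimal pair of points. Our exterior functions are arrival times for the
flow with speed $\si_{k-1}/\si_k$, and two obstacles arise.

First, the equation is fully nonlinear, and its trace can no longer be taken
against a common matrix. What we need at an optimal pair is an inverse concavity
of $\si_k/\si_{k-1}$ for \emph{indefinite} matrices which do not commute.
Proposition~\ref{prop:quotient} provides it, by writing $\si_k/\si_{k-1}$ as a
minimum of quadratic forms on the exterior algebra.

Second, the flow from a set in $\G_k$ cannot remain smooth if the set has
nontrivial topology. Akman deals with critical points by Hopf's lemma. We avoid
them by adding variables. A suitable sublevel set of $h(x)+\ep^2|y|^2$ in
$\R^{n+2p}$ is star-shaped and $k$-convex, so its flow is smooth by the theorem
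of Gerhardt \cite{Ge} and Urbas \cite{U}. Inequality \eqref{eq:AF} would lose
its sharp constant on returning to $\R^n$, but \eqref{eq:BM} does not. This is
why we prove the Brunn--Minkowski inequality first.

Sections~\ref{sec:notation} and~\ref{sec:prelim} contain notation and basic
lemmas. Section~\ref{sec:A} proves the inequalities of Theorem~\ref{thmA},
Section~\ref{sec:BC} proves Theorems~\ref{thmB} and~\ref{thmC}, and
Section~\ref{sec:equality} treats equality in Theorem~\ref{thmA}.

\section{Notation and quermassintegrals}\label{sec:notation}

For a real symmetric matrix $A$ write $A[v]=\langle Av,v\rangle$. Let
$\si_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues, with
$\si_0=1$, and let $T_j(A)=\ar\si_{j+1}/\ar A$. We identify vectors with
diagonal matrices, and put
\[
\Gamma_k=\{A:\ \si_1(A),\dots,\si_k(A)>0\},\qquad
Q_k=\si_k/\si_{k-1}\ \text{ on }\Gamma_k.
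\]
The following facts are standard \cite{CNS}. The set $\Gamma_k$ is an open
convex cone. If $A\in\Gamma_k$ and $P\geq0$, then $A+P$ and $A\oplus P$ lie in
$\Gamma_k$. For a unit vector $v$, and with $A|_{v^\perp}$ the restriction of
the quadratic form,
\begin{gather}
\label{eq:newton}
T_j(A)[v]=\si_j(A|_{v^\perp}),\qquad
\si_{j+1}(A+t\,v\otimes v)=\si_{j+1}(A)+t\,T_j(A)[v],\\
\label{eq:restrict}
A\in\Gamma_{k+1}\ \Longrightarrow\ A|_{v^\perp}\in\Gamma_k.
\end{gather}

A \emph{smooth set} is a nonempty bounded open set with $C^\infty$ boundary. Its
outer unit normal is $\nu$, and its second fundamental form $\ka$ is the
identity on the unit sphere. It is $k$-convex if $\ka\in\Gamma_k$, and
\emph{star-shaped} if $\langle x,\nu\rangle>0$ on the boundary for some choice
of origin. On the boundary of a regular sublevel set of $\phi$,
\begin{equation}\label{eq:level}
\ka=\frac{D^2\phi|_{\nu^\perp}}{|\nabla\phi|},\qquad
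\si_{k-1}(\ka)=\frac{T_{k-1}(D^2\phi)[\nabla\phi]}{|\nabla\phi|^{k+1}}.
\end{equation}

\begin{definition}
Let $1\leq k\leq n-1$. A smooth set $\Om$ belongs to $\G_k$ if
$\Om=\{\phi<0\}$, where $\phi\in C^\infty(\R^n)$, $\phi\to+\infty$ at infinity,
$\nabla\phi\neq0$ on $\{\phi=0\}$, and $D^2\phi\in\Gamma_{k+1}$ on $\R^n$. We
call $\phi$ a \emph{defining function}.
\end{definition}

The class $\G_k$ contains the balls, contains $\G_{k+1}$, and is invariant under
translations and dilations. Its members are $k$-convex by \eqref{eq:restrict}
and \eqref{eq:level}.

For $1\leq k\leq n-1$ we have $W_k=b_kr_k^{n-k}$ and $kb_{k+1}=(n-k)b_k$. If a
smooth set moves with outer normal velocity $f$, then
$\frac d{dt}W_k=k\int f\si_k(\ka)\,dA$ by Reilly's formula \cite{R}. That is,
\begin{equation}\label{eq:variation}
\frac{d}{dt}r_k=\frac{1}{b_{k+1}r_k^{n-k-1}}\int_{\ar\Om}f\,\si_k(\ka)\,dA.
\end{equation}
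In particular, on a $k$-convex set,
\begin{equation}\label{eq:speed}
f=\frac{n-k}{k\,Q_k(\ka)}\quad\Longrightarrow\quad\frac d{dt}r_k=r_k.
\end{equation}

\section{Defining functions, touching pairs and the Hessian quotient}
\label{sec:prelim}

\subsection{Defining functions}
Let $M$ be a smooth convex function of several variables whose partial
derivatives are nonnegative and do not all vanish at any point. By the chain
rule,
\begin{equation}\label{eq:compose}
D^2\phi_1,\dots,D^2\phi_j\in\Gamma_{k+1}\ \Longrightarrow\
D^2\bigl(M(\phi_1,\dots,\phi_j)\bigr)\in\Gamma_{k+1}.
\end{equation}
One such function is the regularized maximum $M_\eta(a,b)$, $\eta>0$. It lies
between $\max\{a,b\}$ and $\max\{a,b\}+\eta$, and equals $\max\{a,b\}$ when
$|a-b|\geq\eta$.

\begin{lemma}\label{lem:defining}
Let $1\leq k\leq n-1$.
\begin{itemize}
\item[(a)] If $\Om\in\G_k$ and $\Psi_t$ is the flow of a compactly supported
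smooth vector field, then $\Psi_t(\Om)\in\G_k$ for small $|t|$.
\item[(b)] Each $\Om\in\G_k$ has a defining function which is a Morse function
and equals $a(|x|^2-R^2)$ for large $|x|$, for some $a,R>0$.
\item[(c)] Let $\psi$ be continuous on $\R^n$, with $\psi\to+\infty$ at infinity
and $\Om=\{\psi<0\}\neq\emptyset$. Suppose that on $\{\psi>-2\delta\}$, for some
$\delta>0$, it is smooth with nonzero gradient and $k$-convex level sets. Then
$\Om\in\G_k$. In particular, star-shaped $k$-convex sets belong to $\G_k$.
\item[(d)] If $E,F$ are nonempty compact sets and $E+F\subset\Om\in\G_k$, then
there is $\Om'\in\G_k$ with $E\subset\Om'$ and $\overline{\Om'}+F\subset\Om$.
\item[(e)] If $\Om\in\G_k$, $u$ is $(k+1)$-admissible in $\Om$, and
$t\in(\min u,0)$ is a regular value of $u$, then $\{u<t\}\in\G_k$.
\end{itemize}
\end{lemma}

\begin{proof}
In parts $(a)$, $(b)$, $(d)$ and $(e)$, let $\phi$ be a defining function of
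$\Om$. For $(a)$, use $\phi\circ\Psi_{-t}$ and the openness of $\Gamma_{k+1}$.

For $(b)$, choose $R$ with $\bar\Om\subset B(0,R)$ and put $q=a(|x|^2-R^2)$. For
large $a$, the function $M_1(\phi,q)$ equals $\phi$ near $\bar\Om$ and $q$ near
$\ar B(0,2R)$. Extended by $q$ outside $B(0,2R)$, it is a defining function,
which we again call $\phi$. Its critical set is compact and misses $\ar\Om$.
Take $\chi\in C_0^\infty(\R^n\setminus\ar\Om)$ equal to $1$ near that set. If
$w$ is a small regular value of $\nabla\phi$, then
$\phi-\chi\langle w,x\rangle$ is as required.

For $(c)$, by \eqref{eq:newton} and compactness of the level sets there is a
smooth function $\Lambda>0$ on $\R$ with
$D^2\psi+\Lambda(\psi)\nabla\psi\otimes\nabla\psi\in\Gamma_{k+1}$ on
$\{\psi\geq-\delta\}$. Solve $g''=\Lambda g'$ with $g(0)=0$ and $g'(0)=1$. Then
$D^2(g\circ\psi)\in\Gamma_{k+1}$ on the same set. Put
$q=\eta|x|^2+g(-\delta/2)$. For small $\eta>0$ we have $q\leq-2\eta$ on
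$\bar\Om$, and $q>g\circ\psi+\eta$ on $\{\psi\leq-\delta\}$. Hence
$M_\eta(q,g\circ\psi)$ is a defining function. For a star-shaped set, take its
gauge minus one as $\psi$.

For $(d)$, choose $\eta>0$ with $\phi\leq-3\eta$ on $E+F$. By uniform
continuity there are $z_1,\dots,z_m\in F$ such that
$\phi(x+z)\leq\max_j\phi(x+z_j)+\eta$ for all $z\in F$ and all $x$ in the
compact set $\bar\Om-F$. Choose $\Lambda>(\log m)/\eta$, and put
\[
\psi(x)=\Lambda^{-1}\log\sum_je^{\Lambda\phi(x+z_j)}.
\]
Then $\max_j\phi(x+z_j)\leq\psi(x)<\max_j\phi(x+z_j)+\eta$, and
$D^2\psi\in\Gamma_{k+1}$ by \eqref{eq:compose}. Let $c\in(-2\eta,-\eta)$ be a
regular value of $\psi$. The set $\Om'=\{\psi<c\}$ has the stated properties.

For $(e)$, take $\Lambda$ so large that $\Lambda\phi+2<u-1$ on $\{u\leq t\}$.
The function equal to $M_1(u,\Lambda\phi+2)-t$ in $\Om$ and to
$\Lambda\phi+2-t$ elsewhere is a defining function of $\{u<t\}$.
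\end{proof}

\subsection{Touching pairs}
Let $\Om_1,\Om_2,\Om$ be smooth sets with $\Om_1+\Om_2\subset\Om$, and let
$d_1,d_2,d$ be their signed distance functions, negative inside. We call $(y,z)$
a \emph{touching pair} if $y\in\bar\Om_1$, $z\in\bar\Om_2$ and $y+z\notin\Om$.

\begin{lemma}\label{lem:touch}
We have $d(y+z)\leq d_1(y)+d_2(z)$ for all $y,z\in\R^n$. If $(y,z)$ is a
touching pair, then $y,z,y+z$ are boundary points of $\Om_1,\Om_2,\Om$ with the
same outer normal $\nu$, and the second fundamental forms $A_1,A_2,A$ at these
points satisfy
\begin{equation}\label{eq:forms}
A[\xi+\eta]\leq A_1[\xi]+A_2[\eta]\qquad\text{for all }\xi,\eta\in\nu^\perp.
\end{equation}
\end{lemma}

\begin{proof}
Put $a=d_1(y)$ and $b=d_2(z)$. Let $y'$ be a point of $\bar\Om_1$ nearest to
$y$. Then $|y-y'|=a_+$, and the closed ball about $y'$ of radius $a_-$ lies in
$\bar\Om_1$. Choose $z'$ in the same way. It follows that
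$d(y'+z')\leq-a_--b_-$, and so $d(y+z)\leq a+b$ because $d$ is $1$-Lipschitz. At
a touching pair all three distances therefore vanish. The function
$d_1(y)+d_2(z)-d(y+z)$ is smooth near that pair and has a minimum there. Its
first and second derivatives give the remaining assertions.
\end{proof}

\subsection{The Hessian quotient}
In this subsection all matrices are $N\times N$, and $1\leq k\leq N$.

\begin{proposition}\label{prop:quotient}
Let $A_1,A_2,A\in\Gamma_k$ satisfy $A[\xi+\eta]\leq A_1[\xi]+A_2[\eta]$ for all
$\xi,\eta\in\R^N$. Then
\begin{equation}\label{eq:quotient}
\frac1{Q_k(A)}\geq\frac1{Q_k(A_1)}+\frac1{Q_k(A_2)}.
\end{equation}
If equality holds, then $A_1\geq0$ and $A_2\geq0$.
\end{proposition}

For positive definite matrices, \eqref{eq:quotient} follows from the concavity
theorem of Marcus and Lopes \cite{ML}, applied to the inverses. In general we use
a variational formula for $Q_k$. Its diagonal case, the next lemma, iterates
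the recursion of \cite{ML} and is a form of Br\"and\'en's representation of
$\Gamma_k$ by a linear matrix inequality \cite{Br}. Kummer \cite{Ku} obtained
such representations in matrix variables. We need the particular form
\eqref{eq:squares} below, so we give a full proof.

For $I\subset\{1,\dots,N\}$ write $Ij=I\cup\{j\}$. For $\ka\in\R^N$, let $\ka|I$
be $\ka$ with the entries indexed by $I$ deleted. Put
$c_m=m!\,(k-1-m)!/k!$ for $0\leq m\leq k-1$. For real numbers $x_I$ with $x_I=0$
whenever $|I|\geq k$, define
\[
e_\ka(x)=\sum_{m=0}^{k-1}c_m\sum_{|I|=m}\ \sum_{j\notin I}\ka_j(x_I-x_{Ij})^2.
\]

\begin{lemma}\label{lem:diagonal}
If $\ka\in\Gamma_k$, then $e_\ka(x)\geq Q_k(\ka)\,x_\emptyset^2$. Equality holds
for
\begin{equation}\label{eq:minimizer}
x_I=\frac{\si_{k-1-|I|}(\ka|I)}{\si_{k-1}(\ka)}\prod_{i\in I}\ka_i
\qquad(|I|\leq k-1).
\end{equation}
\end{lemma}

\begin{proof}
Let $|I|=m\leq k-1$ and $l=k-m$. By \eqref{eq:restrict}, $\ka|I\in\Gamma_l$, and
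we put $q_I=Q_l(\ka|I)$. If $l\geq2$ and $j\notin I$, then
\[
\ka_j+q_{Ij}=\frac{\si_{l-1}(\ka|I)}{\si_{l-2}(\ka|Ij)}>0.
\]
Minimizing over $x_{Ij}$ therefore gives
\begin{equation}\label{eq:square}
\ka_j(x_I-x_{Ij})^2+q_{Ij}x_{Ij}^2\geq\frac{\ka_jq_{Ij}}{\ka_j+q_{Ij}}\,x_I^2
=\frac{\ka_j\si_{l-1}(\ka|Ij)}{\si_{l-1}(\ka|I)}\,x_I^2,
\end{equation}
with equality when $x_{Ij}=\ka_jx_I/(\ka_j+q_{Ij})$. The numbers
\eqref{eq:minimizer} satisfy this relation. The sum over $j\notin I$ of the
right-hand side of \eqref{eq:square} is $l\,q_Ix_I^2$.

Let $e_m$ be the $m$-th term of $e_\ka(x)$, and put
$P_m=\binom km^{-1}\sum_{|I|=m}q_Ix_I^2$. Note that
$(k-m)c_m=\binom km^{-1}$ and $(m+1)c_m=\binom k{m+1}^{-1}$. Multiplying
\eqref{eq:square} by $c_m$ and summing over $I$ and $j$, we get
$e_m+P_{m+1}\geq P_m$ for $m\leq k-2$. Also $e_{k-1}=P_{k-1}$, since
$q_I=\sum_{j\notin I}\ka_j$ when $|I|=k-1$. Adding these relations gives
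$e_\ka(x)\geq P_0=Q_k(\ka)x_\emptyset^2$.
\end{proof}

Let $\mathcal X$ be the vector space of tuples $\omega=(\omega_0,\dots,\omega_k)$,
where $\omega_m$ is a symmetric operator on $\ext^m\R^N$ and $\omega_k=0$. We
regard $\omega_0$ as a number. For $v\in\R^N$ define
$L^m_v\omega:\ext^m\R^N\to\ext^{m+1}\R^N$ by
\[
(L^m_v\omega)\zeta=v\wedge\omega_m\zeta-\omega_{m+1}(v\wedge\zeta).
\]
With the Hilbert--Schmidt inner product and an orthonormal basis
$\mathbf e_1,\dots,\mathbf e_N$, put
\[
\mathcal E_A(\omega)=\sum_{m=0}^{k-1}c_m\sum_{i,j}A_{ij}
\langle L^m_{\mathbf e_i}\omega,L^m_{\mathbf e_j}\omega\rangle.
\]
Since $L^m_v\omega$ is linear in $v$, this does not depend on the basis. Fix one
basis. For $\alpha=(m,I,J)$ with $|I|=m$ and $|J|=m+1$, define
$\xi_\alpha(\omega)\in\R^N$ by
$\langle\xi_\alpha(\omega),v\rangle
=\sqrt{c_m}\,\langle(L_v^m\omega)\mathbf e_I,\mathbf e_J\rangle$. The maps
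$\xi_\alpha$ are linear and independent of $A$, and
\begin{equation}\label{eq:squares}
\mathcal E_A(\omega)=\sum_\alpha A[\xi_\alpha(\omega)].
\end{equation}

\begin{lemma}\label{lem:matrix}
If $A\in\Gamma_k$, then $\mathcal E_A(\omega)\geq Q_k(A)\,\omega_0^2$ for all
$\omega\in\mathcal X$. Equality holds for some $\omega^A\in\mathcal X$ with
$\omega^A_0=1$ and $\omega^A_{k-1}=\ext^{k-1}A/\si_{k-1}(A)$.
\end{lemma}

\begin{proof}
Use a basis of eigenvectors of $A$, with eigenvalues $\ka_j$. For $|I|=|J|$ put
$\omega(I,J)=\langle\omega_{|I|}\mathbf e_I,\mathbf e_J\rangle=\omega(J,I)$. For
$j\notin I$ we have $\mathbf e_j\wedge\mathbf e_I=s(j,I)\mathbf e_{Ij}$, where
$s(j,I)=(-1)^{\#\{i\in I:\,i<j\}}$. Up to sign, the entry
$\langle(L^m_{\mathbf e_j}\omega)\mathbf e_I,\mathbf e_{J'}\rangle$ equals
\[
\begin{array}{ll}
\omega(I,J)-s(j,I)s(j,J)\,\omega(Ij,Jj)&\text{if }j\notin I,\ J'=Jj,\ j\notin J,\\
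\omega(I,J)&\text{if }j\in I,\ J'=Jj,\ j\notin J,\\
\omega(Ij,J')&\text{if }j\notin I,\ j\notin J',
\end{array}
\]
and it vanishes in the remaining case. Setting $c_{-1}=0$, we obtain
\begin{multline}\label{eq:expand}
\mathcal E_A(\omega)=\sum_{m=0}^{k-1}\ \sum_{|I|=|J|=m}\Bigl[
c_m\sum_{j\notin I\cup J}\ka_j
\bigl(\omega(I,J)-s(j,I)s(j,J)\omega(Ij,Jj)\bigr)^2\\
+\omega(I,J)^2\Bigl(c_m\sum_{j\in J\setminus I}\ka_j
+c_{m-1}\sum_{j\in I\setminus J}\ka_j\Bigr)\Bigr].
\end{multline}
Here we used the symmetry of $\omega$ to interchange $I$ and $J$ in the terms
coming from the second case.

Group the pairs $(I,J)$ according to $S=I\setminus J$ and $S'=J\setminus I$.
These are disjoint sets of equal size, and $I=S\cup U$, $J=S'\cup U$ with $U$
disjoint from $S\cup S'$. For $j\notin I\cup J$, the sign
$\tau_j=s(j,I)s(j,J)=s(j,S)s(j,S')$ does not depend on $U$. Define
\[
x^{S,S'}_{S\cup U}=\omega(S\cup U,S'\cup U)\prod_{j\in U}\tau_j
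\qquad(U\cap(S\cup S')=\emptyset,\ |S\cup U|\leq k-1),
\]
and let $x^{S,S'}$ vanish on all other sets. In $e_\ka(x^{S,S'})$, the terms
with $j\notin S\cup S'$, with $j\in S'$, and with $j\in S$ give respectively the
three sums in the bracket of \eqref{eq:expand}. Hence, by
Lemma~\ref{lem:diagonal},
\[
\mathcal E_A(\omega)=\sum_{S,S'}e_\ka(x^{S,S'})
\geq e_\ka(x^{\emptyset,\emptyset})\geq Q_k(A)\,\omega_0^2.
\]
Equality holds for the diagonal operators with entries \eqref{eq:minimizer},
and these have the stated components in degrees $0$ and $k-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quotient}]
Put $q_i=Q_k(A_i)$, $s_1=q_2/(q_1+q_2)$, $s_2=1-s_1$, and
$\omega^i=\omega^{A_i}$. The tuple $s_1\omega^1+s_2\omega^2$ has zeroth
component $1$. By Lemma~\ref{lem:matrix}, \eqref{eq:squares} and the
hypothesis,
\begin{align*}
Q_k(A)&\leq\sum_\alpha A[s_1\xi_\alpha(\omega^1)+s_2\xi_\alpha(\omega^2)]\\
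&\leq s_1^2\,\mathcal E_{A_1}(\omega^1)+s_2^2\,\mathcal E_{A_2}(\omega^2)
=\frac{q_1q_2}{q_1+q_2}.
\end{align*}
This is \eqref{eq:quotient}.

If equality holds, each pair $(s_1\xi_\alpha(\omega^1),s_2\xi_\alpha(\omega^2))$
is a zero of the nonnegative form $A_1[\xi]+A_2[\eta]-A[\xi+\eta]$. Thus
$s_1A_1\xi_\alpha(\omega^1)=s_2A_2\xi_\alpha(\omega^2)$. In degree $m=k-1$ this
says that
$s_1A_1v\wedge\omega^1_{k-1}\zeta=s_2A_2v\wedge\omega^2_{k-1}\zeta$ for all $v$
and $\zeta$. So $\ext^kA_1$ is a positive multiple of $\ext^kA_2$. It is nonzero
since $\si_k(A_1)>0$, and hence $A_1$ and $A_2$ have the same range $V$, with
$\dim V\geq k$.

If $\dim V=k$, then $A_i|_V$ is a $k\times k$ matrix in $\Gamma_k$, so it is
positive definite. If $\dim V>k$, then $A_1^{-1}A_2$, acting on $V$, preserves
every $k$-dimensional subspace and therefore every line. Thus $A_2=\mu A_1$, and
$\mu>0$ since both traces are positive. The hypothesis with $\eta=-\xi$ gives
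$A_1+A_2\geq0$, so again $A_1,A_2\geq0$.
\end{proof}

\section{Proof of the inequalities in Theorem A}\label{sec:A}

Fix $1\leq k\leq n-1$. We treat star-shaped sets first, in every dimension, and
then reduce the general case to them.

\subsection{A convolution of arrival times}
We use the following theorem of Gerhardt \cite{Ge} and Urbas \cite{U}. See also
\cite{GL}.

\begin{theorem}\label{thm:GU}
Let $D\subset\R^n$ be a smooth $k$-convex set with $\langle x,\nu\rangle>0$ on
$\ar D$. There is a smooth family $D_t$, $t\geq0$, of sets with the same
properties, with $D_0=D$, which moves with outer normal velocity
$(n-k)/(kQ_k(\ka))$. As $t\to\infty$, the hypersurfaces $e^{-t}\ar D_t$ converge
smoothly to a sphere centred at the origin.
\end{theorem}

By \eqref{eq:speed}, $r_k(D_t)=e^tr_k(D)$, so the limit sphere has radius
$r_k(D)$. The hypersurfaces $\ar D_t$ foliate $\R^n\setminus D$. Define the
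\emph{arrival time} $u$ of $D$ by $u=t$ on $\ar D_t$ and $u=0$ in $D$. It is
continuous on $\R^n$ and smooth outside $\bar D$, and
\begin{equation}\label{eq:arrival}
|\nabla u|=\frac{k\,Q_k(\ka)}{n-k}\ \text{ on }\ar D_t\ (t>0),\qquad
u(x)=\log\frac{|x|}{r_k(D)}+o(1)\ \text{ as }x\to\infty.
\end{equation}

\begin{proposition}\label{prop:star}
Let $D^1,D^2,D$ be as in Theorem~\ref{thm:GU}, with arrival times $u_1,u_2,u$,
and suppose that $D^1+D^2\subset D$. Then
\begin{equation}\label{eq:convolution}
u(x)\leq\inf\bigl\{\max\{u_1(y),u_2(z)\}:\ x=y+z\bigr\}\qquad(x\in\R^n).
\end{equation}
Consequently $r_k(D)\geq r_k(D^1)+r_k(D^2)$.
\end{proposition}

\begin{proof}
Fix $\theta>1$ and put $Z(y,z)=u(y+z)-\theta\max\{u_1(y),u_2(z)\}$. By
\eqref{eq:arrival}, $Z\to-\infty$ as $|y|+|z|\to\infty$. Suppose that its
maximum is positive, and is attained at $(y,z)$. Put
$t=\max\{u_1(y),u_2(z)\}$ and $s=u(y+z)>0$. Then $t>0$, since
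$\bar D^1+\bar D^2\subset\bar D$.

By maximality, $u\leq s$ on the open set $D^1_t+D^2_t$, which therefore lies in
$D_s$. So $(y,z)$ is a touching pair for $D^1_t,D^2_t,D_s$. By
Lemma~\ref{lem:touch}, $u_1(y)=u_2(z)=t$, and
\[
\nabla u_1(y)=a\nu,\qquad\nabla u_2(z)=b\nu,\qquad\nabla u(y+z)=c\nu
\]
for a unit vector $\nu$ and $a,b,c>0$. Now \eqref{eq:forms},
Proposition~\ref{prop:quotient} and \eqref{eq:arrival} give
$1/c\geq1/a+1/b$. On the other hand, as $\tau\to0$,
\[
Z\Bigl(y+\frac\tau a\nu,\ z+\frac\tau b\nu\Bigr)-Z(y,z)
=\Bigl(\frac ca+\frac cb-\theta\Bigr)\tau+o(\tau).
\]
This is positive for small $\tau<0$, a contradiction. Hence $Z\leq0$, and
letting $\theta\downarrow1$ proves \eqref{eq:convolution}.

Finally, take $y=\tau r_k(D^1)\mathbf e_1$ and $z=\tau r_k(D^2)\mathbf e_1$ in
\eqref{eq:convolution}, let $\tau\to\infty$, and use \eqref{eq:arrival}.
\end{proof}

\subsection{Adding variables}
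Let $\mathcal F$ be the class of Morse functions $h\in C^\infty(\R^n)$ with
$D^2h\in\Gamma_{k+1}$ which, outside some ball, are radial with radial
derivative at least $1$. Put
\[
w_h(s)=W_k(\{h<s\}),\qquad
G_h=|\nabla h|^{-k}\,T_{k-1}(D^2h)[\nabla h].
\]
The first is defined at regular values $s$, with $W_k(\emptyset)=0$, and the
second away from the finitely many critical points. By \eqref{eq:level} and the
coarea formula,
\begin{equation}\label{eq:coarea}
\int_{\R^n}\chi(h)\,G_h\,dx=\int_\R\chi(s)\,w_h(s)\,ds
\end{equation}
for Borel functions $\chi\geq0$. Locally $0\leq G_h\leq C|\nabla h|^{2-k}$, which
is integrable because $h$ is Morse and $k-2<n$. Thus $w_h$ is nonnegative and
locally integrable, vanishes below $\min h$, and grows at most polynomially. In
particular
\[
\mathcal J(h)=\int_\R e^{-s}w_h(s)\,ds<\infty .
\]

For convex functions, inequalities of Pr\'ekopa--Leindler type for $\mathcal J$
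are due to Bobkov, Colesanti and Fragal\`a \cite{BCF} and to Milman and Rotem
\cite{MR}. Deriving such inequalities from bodies in higher dimensions is a
known device, see Klartag \cite{Kl}. Its role here is to produce star-shaped
sets.

\begin{proposition}\label{prop:PL}
Let $0<\la<1$, and let $h_1,h_2,h\in\mathcal F$ satisfy
\begin{equation}\label{eq:PLhyp}
h(\la y+(1-\la)z)\leq\la h_1(y)+(1-\la)h_2(z)\qquad(y,z\in\R^n).
\end{equation}
Then $\mathcal J(h)\geq\min\{\mathcal J(h_1),\mathcal J(h_2)\}$.
\end{proposition}

\begin{proof}
For an integer $p\geq2$ and $0<\ep<1$, put
\[
F(x,x')=h(x)+\ep^2|x'|^2,\qquad
D(h)=\{(x,x')\in\R^n\times\R^{2p}:\ F(x,x')<p\}.
\]
On $\{F=p\}$ we have
\[
\langle(x,x'),\nabla F\rangle=\langle x,\nabla h(x)\rangle+2(p-h(x)),
\qquad p-h(x)\geq0.
\]
The first term on the right is positive for $x$ outside a fixed ball. Inside
that ball the sum is positive once $p$ is large, independently of $\ep$. For
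such $p$, $D(h)$ is a smooth set which is star-shaped about the origin. It is
$k$-convex by \eqref{eq:restrict}, since
$D^2F=D^2h\oplus2\ep^2\mathrm{Id}\in\Gamma_{k+1}$. The same holds for $D(h_1)$
and $D(h_2)$.

By \eqref{eq:PLhyp} and the convexity of $|x'|^2$, we have
$\la D(h_1)+(1-\la)D(h_2)\subset D(h)$. Proposition~\ref{prop:star} in dimension
$n+2p$ and the homogeneity of $r_k$ give
\begin{equation}\label{eq:lifted}
W_k(D(h))\geq\min\{W_k(D(h_1)),W_k(D(h_2))\}.
\end{equation}

We next let $\ep\to0$ with $p$ fixed. Apart from a null set, $\ar D(h)$ is
fibred over $\{h<p\}$ by the spheres $|x'|=\ep^{-1}\sqrt{p-h(x)}$. The Jacobian
of the projection $(x,x')\mapsto x$ on $\ar D(h)$ is $2\ep^2|x'|/|\nabla F|$. The
coarea formula and \eqref{eq:level} give
\[
W_k(D(h))=\frac{|\mathbb S^{2p-1}|}{2\ep^{2p}}\int_{\{h<p\}}(p-h)^{p-1}\,
\frac{T_{k-1}(D^2F)[\nabla F]}{|\nabla F|^k}\,dx,
\]
where the last quotient is evaluated at any point of the fibre over $x$. There
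$\nabla F=(\nabla h,2\ep^2x')$ and $|2\ep^2x'|=2\ep\sqrt{p-h}\to0$. So the
quotient tends to $G_h$ wherever $\nabla h\neq0$. It is bounded by
$C|\nabla F|^{2-k}\leq C'(1+|\nabla h|^{2-k})$, uniformly in $\ep$. By dominated
convergence and \eqref{eq:coarea},
\[
\lim_{\ep\to0}\frac{2\ep^{2p}\,W_k(D(h))}{p^{p-1}|\mathbb S^{2p-1}|}
=\int_\R\Bigl(1-\frac sp\Bigr)_+^{p-1}w_h(s)\,ds.
\]
As $p\to\infty$, the weight tends to $e^{-s}$ and is bounded by
$\max\{e^{-s},e^{-s/2}\}$, so the integral tends to $\mathcal J(h)$. Taking both
limits in \eqref{eq:lifted} completes the proof.
\end{proof}

\subsection{Theorem A (a) and (b)}

\begin{proof}[Proof of Theorem~\ref{thmA} $(a)$]
We first show that if $\Om_1,\Om_2,\Om\in\G_k$ and $0<\la<1$, then
\begin{equation}\label{eq:minform}
\la\Om_1+(1-\la)\Om_2\subset\Om\quad\Longrightarrow\quad
W_k(\Om)\geq\min\{W_k(\Om_1),W_k(\Om_2)\}.
\end{equation}
Take defining functions $\phi_1,\phi_2,\phi$ as in Lemma~\ref{lem:defining}
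$(b)$. The positive part $\phi_+$ is bounded above and below by positive
multiples of $\rho+\rho^2$, where $\rho=\operatorname{dist}(\cdot,\Om)$. The
same is true of $(\phi_i)_+$ and $\rho_i=\operatorname{dist}(\cdot,\Om_i)$. The
inclusion gives $\rho(\la y+(1-\la)z)\leq\la\rho_1(y)+(1-\la)\rho_2(z)$, and
$\tau\mapsto\tau+\tau^2$ is convex and increasing on $[0,\infty)$. After
multiplying $\phi_1$ and $\phi_2$ by a large constant we therefore have
\begin{equation}\label{eq:plus}
\phi_+(\la y+(1-\la)z)\leq\la(\phi_1)_+(y)+(1-\la)(\phi_2)_+(z).
\end{equation}

For $0<\delta<1$ put $g_\delta(\tau)=\delta\log(1+e^{\tau/\delta^2})$. This is a
smooth convex function with $g_\delta'>0$ and
$\tau_+/\delta\leq g_\delta(\tau)\leq\tau_+/\delta+\delta$. By
\eqref{eq:compose}, the functions $h_i=g_\delta\circ\phi_i$ and
$h=g_\delta\circ\phi-\delta$ belong to $\mathcal F$. They satisfy
\eqref{eq:PLhyp} by \eqref{eq:plus}. Hence
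\begin{equation}\label{eq:Jdelta}
e^\delta\mathcal J(g_\delta\circ\phi)\geq
\min\{\mathcal J(g_\delta\circ\phi_1),\mathcal J(g_\delta\circ\phi_2)\}.
\end{equation}
A change of variables gives
\[
\mathcal J(g_\delta\circ\phi)=\int_\R w_\phi(\tau)\,
g_\delta'(\tau)e^{-g_\delta(\tau)}\,d\tau.
\]
Here $g'_\delta e^{-g_\delta}$ is a probability density bounded by
$\delta^{-1}e^{-|\tau|/\delta}$. Since $\phi\in\mathcal F$, the function
$w_\phi$ is locally integrable and of polynomial growth, and it is continuous at
the regular value $0$. So the integral tends to $W_k(\Om)$ as $\delta\to0$. The
same applies to $\phi_1,\phi_2$, and \eqref{eq:minform} follows from
\eqref{eq:Jdelta}.

Now let $\Om_1+\Om_2\subset\Om$, and put $a_i=r_k(\Om_i)>0$. Apply
\eqref{eq:minform} to $\Om_1/a_1$, $\Om_2/a_2$ and $\Om/(a_1+a_2)$, with
$\la=a_1/(a_1+a_2)$. This gives $r_k(\Om)\geq a_1+a_2$.
\end{proof}

\begin{lemma}\label{lem:Phi}
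The functional $\Phi_k$ is monotone, translation invariant and homogeneous of
degree one. Moreover, $\Phi_k(\bar\Om)=r_k(\Om)$ for $\Om\in\G_k$, and
$\Phi_k(K)=r_k(K)$ for convex bodies $K$.
\end{lemma}

\begin{proof}
The first sentence is immediate from \eqref{eq:Phi}. If $\Om,\Om'\in\G_k$ and
$\bar\Om\subset\Om'$, then $\Om+B(0,\delta)\subset\Om'$ for small $\delta$, so
$r_k(\Om)<r_k(\Om')$ by Theorem~\ref{thmA} $(a)$. If $\phi$ defines $\Om$, then
$\{\phi<\delta\}\in\G_k$ for small $\delta>0$, and its $r_k$ tends to $r_k(\Om)$.
Thus $\Phi_k(\bar\Om)=r_k(\Om)$.

For a convex body $K$, take smooth convex sets $\Om_j\supset K$ of positive
curvature which converge to $K$. They belong to $\G_k$ by
Lemma~\ref{lem:defining} $(c)$, and $r_k(\Om_j)\to r_k(K)$. Every $\Om'\in\G_k$
containing $K$ contains $\bar\Om_j$ for large $j$. Hence $\Phi_k(K)=r_k(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA} $(b)$]
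Let $E_1+E_2\subset\Om\in\G_k$. By Lemma~\ref{lem:defining} $(d)$ there is
$\Om_1\in\G_k$ with $E_1\subset\Om_1$ and $\bar\Om_1+E_2\subset\Om$. A second
application gives $\Om_2\in\G_k$ with $E_2\subset\Om_2$ and
$\bar\Om_1+\bar\Om_2\subset\Om$. By part $(a)$,
$r_k(\Om)\geq\Phi_k(E_1)+\Phi_k(E_2)$. Take the infimum over $\Om$ and use
homogeneity.
\end{proof}

\section{Proofs of Theorems B and C}\label{sec:BC}

\subsection{Proof of Theorem B}
Let $1\leq k\leq n-2$ and $\Om\in\G_k$. For small $t>0$, the parallel set
$\Om+B(0,t)$ belongs to $\G_k$, by Lemma~\ref{lem:defining} $(a)$ with a vector
field equal to the gradient of the signed distance near $\ar\Om$.
Theorem~\ref{thmA} $(a)$ gives $r_k(\Om+B(0,t))\geq r_k(\Om)+t$. By
\eqref{eq:variation} with $f=1$,
\[
\frac{W_{k+1}(\Om)}{b_{k+1}\,r_k(\Om)^{n-k-1}}\geq1,
\]
that is, $r_{k+1}(\Om)\geq r_k(\Om)$.

Suppose that equality holds. Then $\Om$ minimizes $r_{k+1}-r_k$ in $\G_k$. Let
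$H_j=\si_j(\ka)/\binom{n-1}{j}$. Lemma~\ref{lem:defining} $(a)$ and
\eqref{eq:variation} give $H_{k+1}=cH_k$ on $\ar\Om$ for a constant $c$. By the
Minkowski formulas $\int H_{j-1}\,dA=\int H_j\langle x,\nu\rangle\,dA$ of Hsiung
\cite{Hs},
\[
\int_{\ar\Om}H_k\,dA=c\int_{\ar\Om}H_k\langle x,\nu\rangle\,dA
=c\int_{\ar\Om}H_{k-1}\,dA.
\]
In particular $c>0$. Newton's inequality $H_k^2\geq H_{k-1}H_{k+1}$ gives
$H_k\geq cH_{k-1}$, so equality holds in it at every point. As $H_{k+1}>0$, every
point is umbilic, with $\ka=c\,\mathrm{Id}$. Thus $\Om$ is a union of $m$
disjoint balls of radius $1/c$, and $r_j(\Om)=m^{1/(n-j)}/c$. Equality forces
$m=1$.

Since $\G_k\subset\G_j$ for $1\leq j\leq k$, the same argument applies to
$r_{j+1}\geq r_j$. The inequality $r_1\geq r_0$ is the isoperimetric inequality.
This proves $(a)$. If $E\subset\Om\in\G_{k+1}$, then $\Om\in\G_k$ and
$r_{k+1}(\Om)\geq r_k(\Om)\geq\Phi_k(E)$, which proves $(b)$. \qed

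\subsection{Proof of Theorem C}
With Theorems~\ref{thmA} and~\ref{thmB} in hand, we can follow the method of Tso
\cite{Ts} and Trudinger \cite{T2}. Note that $u<0$ in $\Om$, since $\Delta u>0$.
Let $\mathcal R$ be the set of regular values of $u$ in $(\min u,0)$. It is
open, and has full measure by Sard's theorem. For $t\in\mathcal R$ put
$\Om_t=\{u<t\}$. Then $\Om_t\in\G_{k-1}$ by Lemma~\ref{lem:defining} $(e)$. The
function $\rho(t)=r_{k-1}(\Om_t)$ is smooth on $\mathcal R$.

Let $L=\sup|\nabla u|$. If $t<t'$ lie in $\mathcal R$, then
$\Om_t+B(0,(t'-t)/L)\subset\Om_{t'}$, and also $\Om_t+B(0,|t|/L)\subset\Om$.
Theorem~\ref{thmA} $(a)$ gives
\[
\rho(t')\geq\rho(t)+(t'-t)/L,\qquad R\geq\rho(t)+|t|/L.
\]
It follows that $v(r)=-|\{t\in\mathcal R:\rho(t)>r\}|$ is nondecreasing and
$L$-Lipschitz on $[0,R]$, with $v(0)=\min u$, $v(R)=0$, and $v(\rho(t))=t$ for
$t\in\mathcal R$. On the open set $\rho(\mathcal R)$ we have
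$v'(\rho(t))=1/\rho'(t)>0$, so $\{u^\star<t\}=B(0,\rho(t))$. Elsewhere $v'=0$
almost everywhere, because
$\int_{\rho(\mathcal R)}v'\,dr=|\mathcal R|=v(R)-v(0)$.

Theorem~\ref{thmB} $(a)$, with $k-1$ in place of $k$, gives
\begin{equation}\label{eq:useB}
|\Om_t|\leq|B(0,\rho(t))|,\qquad W_k(\Om_t)\geq b_k\,\rho(t)^{n-k}.
\end{equation}
The first inequality proves $\|u\|_q\leq\|u^\star\|_q$. The rows of
$T_{k-1}(D^2u)$ are divergence free, and
$\operatorname{tr}(T_{k-1}(D^2u)D^2u)=k\si_k(D^2u)$. The divergence theorem with
\eqref{eq:level}, and \eqref{eq:variation} with normal velocity $1/|\nabla u|$,
give respectively
\begin{equation}\label{eq:reilly}
\int_{\ar\Om_t}\si_{k-1}(\ka)|\nabla u|^k\,dA=k\int_{\Om_t}\si_k(D^2u)\,dx,
\qquad
\int_{\ar\Om_t}\frac{\si_{k-1}(\ka)}{|\nabla u|}\,dA=b_k\rho^{n-k}\rho'.
\end{equation}
Since $\si_{k-1}(\ka)>0$, H\"older's inequality bounds $W_k(\Om_t)^{k+1}$ by the
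first of these quantities times the $k$-th power of the second. With
\eqref{eq:useB} we obtain
\begin{equation}\label{eq:key}
\frac{b_k}k\,\rho(t)^{n-k}\,v'(\rho(t))^k\leq\int_{\Om_t}\si_k(D^2u)\,dx
\qquad(t\in\mathcal R).
\end{equation}
Integrating over $t\in\mathcal R$ and substituting $t=v(r)$ proves
\eqref{eq:PS}, and hence $(a)$.

By the first inequality in \eqref{eq:useB}, the right-hand side of
\eqref{eq:key} is at most $\int_{B(0,\rho(t))}f^\#\,dy$. So $v'(r)$ is bounded
by the integrand in \eqref{eq:Talenti} for almost every $r$. This proves $(b)$.

For $(c)$, put $\mu=\la_k(B(0,R))$. By uniqueness, the eigenfunction of the ball
has the form $\psi(|x|)$. It is strictly subharmonic, so $\psi'>0$ on $(0,R)$,
and the first identity in \eqref{eq:reilly} reads
\[
\frac{b_k}{k}\,s^{n-k}\psi'(s)^k=\mu\int_{B(0,s)}|\psi(|x|)|^k\,dx.
\]
By H\"older's inequality,
$|v(r)|^{k+1}\leq|\psi(r)|^k\int_r^R(v')^{k+1}(\psi')^{-k}\,ds$. Integrating over
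the ball and using Fubini's theorem, we get
\[
\mu\int_{B(0,R)}|u^\star|^{k+1}\,dx\leq\frac{b_k}k\int_0^Rs^{n-k}v'(s)^{k+1}\,ds.
\]
If $u$ is the eigenfunction of $\Om$, part $(a)$ now gives
\[
\mu\int_\Om|u|^{k+1}\,dx\leq\mu\int_{B(0,R)}|u^\star|^{k+1}\,dx
\leq\int_\Om|u|\,\si_k(D^2u)\,dx=\la_k(\Om)\int_\Om|u|^{k+1}\,dx.
\]
Thus $\la_k(\Om)\geq\mu$. If equality holds, then $r_0(\Om_t)=r_{k-1}(\Om_t)$
for almost every $t$. By Theorem~\ref{thmB} $(a)$ these sets are balls, and so
is their increasing union $\Om$. \qed

\section{Proof of equality in Theorem A}\label{sec:equality}

Let $1\leq k\leq n-2$, and let $\Om_1,\Om_2,\Om\in\G_k$ satisfy
$\Om_1+\Om_2\subset\Om$ and
\begin{equation}\label{eq:equal}
r_k(\Om)=r_k(\Om_1)+r_k(\Om_2).
\end{equation}

\begin{lemma}\label{lem:convex}
The second fundamental forms of $\ar\Om_1$ and $\ar\Om_2$ are positive
semidefinite at every point.
\end{lemma}

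\begin{proof}
Let $f_1,f_2,f$ be the velocities in \eqref{eq:speed} on the three boundaries.
By Lemma~\ref{lem:touch} and Proposition~\ref{prop:quotient},
$f(y+z)\geq f_1(y)+f_2(z)$ on the compact set of touching pairs. Suppose that
$\ka$ has a negative eigenvalue at some point of $\ar\Om_1$. Then it has one
throughout a closed neighbourhood $U$ of that point in $\ar\Om_1$, and the
inequality is strict for all touching pairs with $y\in U$. By compactness there
is a smooth function $g\geq0$, supported in $U$ and not identically zero, such
that for every $\theta>1$,
\begin{equation}\label{eq:strict}
\theta f(y+z)>f_1(y)+g(y)+f_2(z)\qquad\text{for all touching pairs }(y,z).
\end{equation}

Move $\Om_1,\Om_2,\Om$ by the flows of compactly supported vector fields whose
normal components are $f_1+g$, $f_2$ and $\theta f$. For small $t>0$ this gives
sets $\Om_{1,t},\Om_{2,t},\Om_t$ in $\G_k$. We claim that
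$\Om_{1,t}+\Om_{2,t}\subset\Om_t$ for small $t>0$. Otherwise, along a sequence
$t\downarrow0$, there are $y_t\in\Om_{1,t}$ and $z_t\in\Om_{2,t}$ with
$y_t+z_t\notin\Om_t$. We may assume that $(y_t,z_t)$ converges, and its limit
$(y,z)$ is a touching pair. The first assertion of Lemma~\ref{lem:touch} gives
\[
t\theta f(y+z)+o(t)\leq d(y_t+z_t)\leq d_1(y_t)+d_2(z_t)
\leq t\bigl(f_1(y)+g(y)+f_2(z)\bigr)+o(t),
\]
contrary to \eqref{eq:strict}. This proves the claim.

By Theorem~\ref{thmA} $(a)$ and \eqref{eq:equal}, the function
$r_k(\Om_t)-r_k(\Om_{1,t})-r_k(\Om_{2,t})$ has nonnegative derivative at $t=0$.
In view of \eqref{eq:variation} and \eqref{eq:speed}, this means that
\[
\theta r_k(\Om)\geq r_k(\Om_1)+r_k(\Om_2)
+\frac{1}{b_{k+1}r_k(\Om_1)^{n-k-1}}\int_{\ar\Om_1}g\,\si_k(\ka)\,dA.
\]
The last term is positive and independent of $\theta$. Letting
$\theta\downarrow1$ contradicts \eqref{eq:equal}. The argument for $\Om_2$ is
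the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA} $(c)$]
Suppose that \eqref{eq:equal} holds and that $\Om_1,\Om_2$ are connected. By
Lemma~\ref{lem:convex} their closures are locally convex, and hence convex by
the Tietze--Nakajima theorem. Put $K=\bar\Om_1+\bar\Om_2\subset\bar\Om$.

If some point of $\ar\Om$ were outside $K$, we could push $\ar\Om$ inward near
that point without meeting $K$. By Lemma~\ref{lem:defining} $(a)$ and
\eqref{eq:variation}, this would give a set in $\G_k$ which contains
$\Om_1+\Om_2$ and has smaller $r_k$, contrary to part $(a)$. So
$\ar\Om\subset K$. Since $K$ is convex, $\bar\Om=K$ and $\Om=\Om_1+\Om_2$.

Thus \eqref{eq:equal} is the case of equality in the classical inequality
\eqref{eq:BM} for two convex bodies with interior points. When $n-k\geq2$, it
occurs only for homothetic bodies \cite[Section~7.6]{S}. The converse follows
from the homogeneity and translation invariance of $r_k$.
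\end{proof}

\end{document}
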